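\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\oo}{\mathcal O}
\newcommand{\bb}{\mathbf b}
\newcommand{\vv}{\mathcal V}
\newcommand{\LL}{\mathcal L}

\begin{document}

\title{On polynomial partitions over discrete valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a discrete valued field with finite residue field, of any characteristic. We prove a polynomial partitioning theorem for finite subsets of $K^d$, with the same exponent as over the real numbers. The cells are residue classes of a model built by successive augmentations. We deduce the Szemer\'edi--Trotter theorem over $\F_q(t)$ with the sharp exponent $4/3$, the analogous bound for all relations defined by polynomial equations and inequalities of values, and the lower bound $N^{1-\varepsilon}$ in the distinct distances problem of Erd\H{o}s.
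\end{abstract}

\maketitle

\section{Introduction}

In 1936, S. MacLane showed how to separate the roots of a polynomial over a discrete valued field $(K,v)$ by augmenting a valuation on $K[x]$ one step at a time \cite{ML}. The types of J. Montes record this process. An equivalence class of types is a valuation together with a maximal ideal in degree zero of its graded algebra, and E. Nart proved that it is determined by the prime polynomials which represent it \cite{Nart}. Geometrically, it is a closed point of the special fibre of a normal model of $\PP^1$. Thus, types cut a finite subset of the line into clusters, and an augmentation breaks a cluster which is too large.

Over $\mathbb R$, cutting finite sets into cells is the basic tool of incidence geometry. In 1983, E. Szemer\'edi and W. Trotter proved that $m$ points and $n$ lines in $\mathbb R^2$ have $O(m^{2/3}n^{2/3}+m+n)$ incidences \cite{ST}. In 1992, J. Matou\v sek showed that a finite subset of $\mathbb R^d$ splits into about $r$ equal parts, of which a hyperplane crosses $O(r^{1-1/d})$ \cite{Mat}. L. Guth and N. Katz obtained partitions by polynomials from the Borsuk--Ulam theorem, and used them for the distinct distances problem \cite{GK}. This led to incidence bounds for all semialgebraic relations \cite{FPSSZ}, with an $\varepsilon$ in the exponent that was later removed \cite{TY}; see also \cite{Walsh}.

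These methods rely on the topology of $\mathbb R$. In characteristic $p$ their conclusions may fail, since a finite plane has $N$ points, about $N$ lines and about $N^{3/2}$ incidences. The improvements known for arbitrary fields, such as \cite{SZ}, require the sets to be small in terms of $p$. However, $\F_q(t)$ contains no large finite field. For this field, T. Bloom and T. Jones proved a sum-product estimate with exponent $6/5-\varepsilon$ \cite{BJ}. M. Bays and J.-F. Martin obtained power savings for incidences over all valued fields with finite residue field, by model theory, with exponents weaker than the real ones \cite{BM}.

In this paper we carry the augmentation process to several variables, where it takes over the role of the Borsuk--Ulam theorem. Throughout, $(K,v)$ is a discrete valued field with residue field $\F_q$. A \emph{range of degree $D\ge1$} is a set
$$
\{x\in K^d\mid v(f(x))\le v(g(x))\},\qquad f,g\in K[x_1,\dots,x_d],\quad \deg f,\deg g\le D.
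$$
For $f=0$ this is the zero set of $g$. A set \emph{crosses} a cell if it contains some of its points, but not all.

\begin{theorem}\label{main}
Let $P\subset K^d$ have $m$ elements, and let $1\le r\le m$. There is a partition of $P$ into at most $c_d\,q^d\,r$ cells, each with at most $m/r$ elements, such that for all $D$ every range of degree $D$ crosses at most
$$
c_d\,q^{d-1}D\,r^{1-1/d}
$$
cells. The constant $c_d$ depends only on $d$.
\end{theorem}

No point of $P$ is left aside on an exceptional hypersurface. The main consequences are the following.

\begin{theorem}\label{zar}
Let $d,e\ge2$, and let $R\subset K^d\times K^e$ be a Boolean combination of at most $D$ ranges of degree $D$. Let $P\subset K^d$, $Y\subset K^e$ have $m$ and $n$ elements. Suppose that $R$ contains no product $P'\times Y'$ with $P'\subset P$, $Y'\subset Y$ and $|P'|=|Y'|=u$. Then,
$$
|R\cap(P\times Y)|\le C\Big(m^{\frac{de-e}{de-1}}\,n^{\frac{de-d}{de-1}}+m+n\Big),\qquad C=C(q,d,e,D,u).
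$$
\end{theorem}

\begin{corollary}\label{st}
Any $m$ points and $n$ lines in $K^2$ have $O_q(m^{2/3}n^{2/3}+m+n)$ incidences. Any finite $A\subset K$ satisfies $\max\{|A+A|,|AA|\}\gg_q|A|^{5/4}$.
\end{corollary}

\begin{theorem}\label{dist}
Let $F/K$ be a separable quadratic extension, with norm $\operatorname{N}$. For any $\varepsilon>0$, a set $P\subset F$ of $N$ points determines $\gg_{q,\varepsilon}N^{1-\varepsilon}$ distinct values $\operatorname{N}(a-b)$, with $a,b\in P$.
\end{theorem}

Every finitely generated field embeds in a local field. Hence, Corollary \ref{st}, Theorem \ref{dist}, and Theorem \ref{zar} for constructible relations hold over every finitely generated field, with constants depending on the field.

The paper is organized as follows. In section \ref{secFrames} we attach types to points of $K^d$, we count them, and we balance them by augmentation. In section \ref{secPartition} we prove Theorem \ref{main}. Section \ref{secInc} contains the applications. In section \ref{secExample} we work out an augmentation and check that the incidence bound of Corollary \ref{st} is sharp.

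Let us indicate the origin of the ideas. The augmentation of lattices is an elementary modification in the manner of Langton \cite{Lan}, and its outcome is a non-archimedean counterpart of the isotropic position of Forster \cite{For}. Proposition \ref{count} adapts the usual B\'ezout bound for points over finite fields. Lemma \ref{envelope} is a form of a bound of Chardin and Philippon \cite{CP}, and the closure in bounded degree appears in \cite{NW}. Once the partitions are available, the applications follow the real arguments of \cite{FPSSZ}, \cite{El}, \cite{ES} and \cite{Guth}.

Our comparison with earlier results on incidences is limited to the works cited. We do not treat non-discrete valuations, which are allowed in \cite{BM}. We have not optimized the dependence on $q$, and Theorem \ref{dist} falls short of the bound $N/\log N$ known over $\mathbb R$.

\section{Frames and their types}\label{secFrames}

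Let $\oo$ be the valuation ring of $K$ and $\pi$ a uniformizer. Let $\breve K$ be the completion of the maximal unramified extension of the completion of $K$, and let $\Omega$ be an algebraic closure of $\breve K$. A \emph{variety} is an irreducible closed subset of $\Omega^d$, and its degree is that of its projective closure. We write $K[x]_E$ for the space of polynomials of degree at most $E$ in $x=(x_1,\dots,x_d)$.

\subsection{The type of a point}

\begin{definition}
A \emph{frame of degree} $E\ge1$ is a finite family $\bb=(b_0,\dots,b_h)$ spanning $K[x]_E$. For $x\in K^d$, let $\overline\bb(x)\in\PP^h(\F_q)$ be the reduction of $(b_0(x):\cdots:b_h(x))\in\PP^h(K)$. The non-empty fibres of $\overline\bb$ are the \emph{classes} of $\bb$.
\end{definition}

Let $V$ be a variety. It is defined over a finite extension $L$ of $\breve K$, whose valuation ring $A$ is a complete discrete valuation ring with residue field $k=\overline{\F}_q$. After homogenization, $\bb$ embeds the projective closure of $V$ in $\PP^h_L$. Let $\vv$ be the normalization of the closure of the image in $\PP^h_A$. Since $A$ is excellent, $\vv\to\PP^h_A$ is finite. Thus, $\vv$ is an integral normal scheme, projective and flat over $A$.

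\begin{definition}
A \emph{type} of $(V,\bb)$ is a closed point of the special fibre $\vv_k$ whose image lies in $\PP^h(\F_q)$.
\end{definition}

For each $x\in V\cap K^d$ we fix a closed point $\tilde x$ of $\vv_L$ above $x$. As $A$ is henselian, the closure of $\tilde x$ meets $\vv_k$ in a single point. This point lies above $\overline\bb(x)$, and we call it the \emph{type of $x$}. In particular, points of the same type belong to the same class.

\subsection{Counting types}

The next result is the only place where the finiteness of the residue field is used. The bounds do not depend on the choice of the frame.

\begin{proposition}\label{count}
Let $V$ be a variety of dimension $i$, and $\bb$ a frame of degree $E$.
\begin{enumerate}
\item There are at most $\deg V\,((q+1)E)^i$ types of $(V,\bb)$. In particular, this bounds the number of classes of $\bb$ which meet $V$.
\item Suppose $i\ge1$. Let $P\subset V\cap K^d$ be partitioned by types, and take $f,g\in K[x]_D$ such that $f$ has no zero in $P$. Then, the range $v(f)\le v(g)$ crosses at most $D\deg V\,((q+1)E)^{i-1}$ parts.
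\end{enumerate}
\end{proposition}

\begin{proof}
Let $H$ be the pull-back to $\vv_L$ of the hyperplane class of $\PP^d$. The hyperplane class of $\PP^h$ pulls back to $EH$. For an integral closed subscheme $Y\subset\vv_L$ of dimension $j$, let $\deg Y=Y\cdot H^j$ and let $\mathcal Y$ be its closure in $\vv$. We claim that
\begin{equation}\label{claim}
\mathcal Y\ \text{ contains at most }\ \deg Y\,((q+1)E)^j\ \text{ types.}
\end{equation}

For $j=0$, the special fibre of $\mathcal Y$ has one point. Suppose $j\ge1$. The components of $\mathcal Y_k$ have dimension $j$ and are finite over $\PP^h_k$. The forms
$$
X_a^qX_b-X_aX_b^q,\qquad 0\le a,b\le h,
$$
have the finite set $\PP^h(\F_q)$ as their common zero locus in $\PP^h_k$. Since $k$ is infinite, some $A$-linear combination $G$ of these forms vanishes identically on no component of $\mathcal Y_k$.

By Krull's principal ideal theorem, the components of the zero locus of $G$ in $\mathcal Y$ have codimension one. Hence, none of them lies in $\mathcal Y_k$. They are therefore the closures of subvarieties $Y'\subset Y$ of dimension $j-1$, with $\sum\deg Y'\le(q+1)E\deg Y$. Since $G$ vanishes at all types, (\ref{claim}) follows by induction. For $Y=\vv_L$ we get (1).

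To prove (2) we may assume that $P$ is non-empty, so that $\varphi=g/f$ is a rational function on $\vv$. Choose $c\in A$ such that $\varphi-c$ is non-zero and has no zero along a component of $\vv_k$. This is possible because each component excludes at most one residue class for $c$. The zeros of $\varphi-c$ are then the closures of some components of the divisor of $g-cf$ on $\vv_L$, where $g-cf$ is regarded as a form of degree $D$. By (\ref{claim}), these zeros contain at most $D\deg V\,((q+1)E)^{i-1}$ types.

Let $\tau$ be any other type. Since $\vv$ is normal, $\psi=1/(\varphi-c)$ is regular at $\tau$. If $x\in P$ has type $\tau$, then $\psi(x)$ belongs to $A$ and reduces to $\psi(\tau)$. Thus,
$$
v(g(x))<v(f(x))\iff v(\psi(x))>0\iff\psi(\tau)=0.
$$
The last condition depends only on $\tau$, so that this part is not crossed.
\end{proof}

The hypothesis on $f$ is harmless. Given a finite set $P$, take $\eta\in K^*$ whose value exceeds all finite values of $v(f)$ and $v(g)$ on $P$. Then,
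\begin{equation}\label{perturb}
f(x)+\eta\ne0,\qquad v(f(x))\le v(g(x))\iff v(f(x)+\eta)\le v(g(x)),
\end{equation}
for all $x\in P$.

\subsection{Augmentation of lattices}

For $X\subset\Omega^d$, let $H_X(E)$ be the dimension of the space of functions on $X$ given by polynomials of degree at most $E$. Clearly, $H_{X\cup X'}\le H_X+H_{X'}$. If $X\subset K^d$ is finite, then $H_X(E)$ is the rank of the evaluation maps $e_x\in K[x]_E^*$, for $x\in X$.

\begin{proposition}\label{balance}
Let $T\subset K^d$ be finite, $E\ge1$ and $s>0$. Suppose that
\begin{equation}\label{hall}
|T'|\le s\,H_{T'}(E)\quad\text{for all }\ T'\subset T.
\end{equation}
Then, there is a frame of degree $E$ each of whose classes contains at most $s$ points of $T$.
\end{proposition}

\begin{proof}
An $\oo$-lattice $\Lambda$ in $K[x]_E^*$ yields a frame, namely the dual of any $\oo$-basis of $\Lambda$. Let $o_\Lambda(x)$ be the largest integer $j$ with $e_x\in\pi^j\Lambda$. Two points are in the same class if and only if their vectors $\pi^{-o_\Lambda(x)}e_x$ span the same line in $\Lambda/\pi\Lambda$.

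Fix a lattice $\Lambda_0$ containing $e_x$ for all $x\in T$. For $\Lambda\supset\Lambda_0$, consider
$$
\Phi(\Lambda)=\sum_{x\in T}o_\Lambda(x)-s\,\operatorname{length}(\Lambda/\Lambda_0).
$$
Suppose that a class contains more than $s$ points of $T$, and let $w\in\Lambda$ lift a generator of its line. We define the \emph{augmented lattice}
$$
\Lambda'=\Lambda+\oo\,\pi^{-1}w.
$$
The length grows by one. No $o_\Lambda(x)$ decreases, and it grows for all $x$ in the class, because $\pi^{-o_\Lambda(x)}e_x\in\oo w+\pi\Lambda=\pi\Lambda'$. Thus, $\Phi$ grows at least by $\lfloor s\rfloor+1-s>0$. It suffices to show that $\Phi$ is bounded above, since then the process must stop.

Order $T$ by decreasing values of $o_\Lambda$, and let $B$ be the set of those $x$ for which $e_x$ is not in the span of the preceding vectors. For $j\ge1$, the set $T_j=\{x\in T\mid o_\Lambda(x)\ge j\}$ has rank $|B\cap T_j|$. By (\ref{hall}),
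$$
\sum_{x\in T}o_\Lambda(x)=\sum_{j\ge1}|T_j|\le s\sum_{j\ge1}|B\cap T_j|=s\sum_{x\in B}o_\Lambda(x).
$$
The last sum is the length of $M'/M$, where
$$
M=\bigoplus_{x\in B}\oo\,e_x\subset\Lambda_0,\qquad M'=\bigoplus_{x\in B}\oo\,\pi^{-o_\Lambda(x)}e_x\subset\Lambda.
$$
The kernel of $M'/M\to\Lambda/\Lambda_0$ lies in $(KM\cap\Lambda_0)/M$, whose length $c_B$ is finite and depends only on $B$ and $\Lambda_0$. Hence, $\Phi(\Lambda)\le s\,c_B$. This ends the proof, because there are finitely many possibilities for $B$.
\end{proof}

We already obtain the analogue of the partition of Guth and Katz.

\begin{corollary}\label{gk}
Let $P\subset K^d$ be finite and $E\ge1$. There are a subset $Q\subset P$ lying on a hypersurface of degree at most $E$, and a frame of degree $E$ whose classes contain at most $|P|/\binom{E+d}{d}$ points of $P\setminus Q$ each.
\end{corollary}

\begin{proof}
We may assume $P\ne\emptyset$. Take $s=|P|/\binom{E+d}d$, and let $Q\subset P$ be a smallest subset maximizing $|Q|-sH_Q(E)$. If $Q$ is non-empty, the maximum is positive, so that $H_Q(E)<\binom{E+d}d$. Thus, in any case $Q$ lies on a hypersurface of degree at most $E$. By subadditivity of $H$ and maximality, $P\setminus Q$ satisfies (\ref{hall}).
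\end{proof}

\section{The partition theorem}\label{secPartition}

In order to dispose of the exceptional set $Q$, we cover it with varieties whose degrees are controlled by its Hilbert function.

\subsection{Hilbert functions and degrees}

For any $X\subset\Omega^d$ and positive integers $j,E$, we have
\begin{equation}\label{doubling}
H_X(jE)\le j^dH_X(E).
\end{equation}
In fact, $H_X(E)$ counts the standard monomials of degree at most $E$ of the ideal of $X$, for a graded monomial order. A divisor of a standard monomial is standard, and the map $x^\alpha\mapsto x^{\lfloor\alpha/j\rfloor}$ has fibres of size at most $j^d$.

\begin{lemma}\label{isolated}
Let $Y$ be an algebraic subset of affine $n$-space over an algebraically closed field $\kappa$, defined by equations of degree at most $E$. For any isolated point $a$ of $Y$, there is a polynomial of degree at most $nE$ equal to $1$ at $a$ and to $0$ on $Y\setminus\{a\}$.
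\end{lemma}

\begin{proof}
We use the B\'ezoutian duality of \cite{SS}. The point $a$ is an isolated zero of $n$ general linear combinations $g_1,\dots,g_n$ of the equations. The local ring $B_a$ is then a finite-dimensional direct factor of $B=\kappa[x]/(g_1,\dots,g_n)$. Write
$$
g_i(x)-g_i(y)=\sum_jg_{ij}(x,y)(x_j-y_j),\qquad\deg g_{ij}<E,
$$
and let $\Delta=\det(g_{ij})$. By Cramer's rule, $(x_j-y_j)\Delta=0$ in $B\otimes_\kappa B$. Hence,
$$
\theta\colon\operatorname{Hom}_\kappa(B_a,\kappa)\longrightarrow B,\qquad\lambda\longmapsto(1\otimes\lambda)(\Delta),
$$
is $B$-linear, and so its image lies in $B_a$. The socle of the source is spanned by the evaluation at $a$, whose image $\Delta(x,a)$ is non-zero: it generates the socle of the complete intersection $B_a$, by Wiebe's lemma \cite{Wiebe}. Thus, $\theta$ is injective and its image is $B_a$. In particular, the idempotent of $B_a$ has a representative of degree at most $nE$.
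\end{proof}

\begin{lemma}\label{envelope}
Let $Q\subset K^d$ be finite and $E\ge1$. There is a finite family of varieties $V$ covering $Q$, such that
$$
\sum_V\deg V\cdot E^{\dim V}\le d!\,(d+1)^{d+1}H_Q(E).
$$
\end{lemma}

\begin{proof}
Let $Y$ be the common zero set of all polynomials of degree at most $E$ vanishing on $Q$. Then, $H_Y(E)=H_Q(E)$. We take the irreducible components of $Y$. Let $\delta_i$ be the sum of the degrees of those of dimension $i$.

After a general linear change of coordinates, the geometric generic fibre of the projection of these components to $(x_1,\dots,x_i)$ consists of $\delta_i$ distinct points. They are isolated in the geometric generic fibre of $Y$. By Lemma \ref{isolated}, some $\delta_i$ monomials in $x_{i+1},\dots,x_d$, of degree at most $dE$, are linearly independent on these points over $\Omega(x_1,\dots,x_i)$. Their products with the monomials in $x_1,\dots,x_i$ of degree at most $E$ are linearly independent on $Y$. By (\ref{doubling}),
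$$
\delta_i\,E^i/i!\le\delta_i\binom{E+i}{i}\le H_Y((d+1)E)\le(d+1)^dH_Q(E).
$$
The lemma follows by summing over $0\le i\le d$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $s=m/r\ge1$ and $E_0=\lceil r^{1/d}\rceil$. We first split $P$ into pieces $Q$, each with a degree $E_Q\ge E_0$, such that $Q$ satisfies (\ref{hall}) in degree $E_Q$ and
\begin{equation}\label{total}
\sum_QH_Q(E_Q)\le(2^d+3^d)\,r.
\end{equation}

Let $T$ be the set of points not yet assigned; initially, $T=P$. If $T$ satisfies (\ref{hall}) in degree $E_0$, we take it as the last piece, with degree $E_0$. It contributes at most $(E_0+1)^d\le3^dr$ to (\ref{total}).

Otherwise, let $E\ge E_0$ be the largest degree in which (\ref{hall}) fails for $T$. It exists because $s\ge1$ and $H_{T'}(E)=|T'|$ for $E\ge m$. Choose $Q\subset T$ with $|Q|>sH_Q(E)$, and let $E_Q=E+1$. By the maximality of $E$, the set $Q$ satisfies (\ref{hall}) in degree $E_Q$. By (\ref{doubling}),
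$$
H_Q(E_Q)\le2^dH_Q(E)<2^d|Q|/s.
$$
We remove $Q$ from $T$ and repeat. These pieces are disjoint, so that they contribute at most $2^dm/s=2^dr$. This proves (\ref{total}).

For each piece $Q$, take the frame of degree $E_Q$ given by Proposition \ref{balance} and the varieties given by Lemma \ref{envelope}. Assign each point of $Q$ to one of these varieties containing it. Two points are put in the same cell if they belong to the same piece, are assigned to the same variety, and have the same type on it.

Each cell lies in a class, so that it has at most $s$ points. By Proposition \ref{count}(1), the number of cells is at most
$$
\sum_Q\sum_V\deg V\,((q+1)E_Q)^{\dim V}\ll_dq^d\sum_QH_Q(E_Q)\ll_dq^d\,r.
$$
Finally, consider a range of degree $D$. By (\ref{perturb}), we may assume that $f$ has no zero in $P$. A cell on a variety of dimension zero is a single point, which cannot be crossed. By Proposition \ref{count}(2), the number of crossed cells is at most
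$$
\sum_Q\sum_{\dim V\ge1}D\deg V\,((q+1)E_Q)^{\dim V-1}\ll_dq^{d-1}D\sum_Q\frac{H_Q(E_Q)}{E_Q}\ll_dq^{d-1}D\,\frac r{E_0}.
$$
Since $E_0\ge r^{1/d}$, this ends the proof. \qed

\section{Incidence bounds}\label{secInc}

\subsection{Relations defined by ranges}

Proposition \ref{count} also bounds the number of patterns of a family of ranges. A bound with the same exponent is known over all valued fields \cite{BP}.

\begin{lemma}\label{patterns}
The points of $K^e$ have at most $((q+1)zD)^e$ patterns of membership in $z$ given ranges of degree $D$.
\end{lemma}

\begin{proof}
Choose a point for each pattern. By (\ref{perturb}), we may assume that the ranges are $v(f_i)\le v(g_i)$, with no $f_i$ vanishing at a chosen point. Consider the frame of degree $zD$ formed by the $2^z$ products $\prod_ih_i$, with $h_i\in\{f_i,g_i\}$, together with all monomials of degree at most $zD$ multiplied by a very large power of $\pi$. By the Segre embedding, the class of a chosen point determines the reductions of all $(f_i:g_i)$, and hence its pattern. Now apply Proposition \ref{count}(1) to the whole space.
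\end{proof}

We need the following combinatorial result.

\begin{theorem}[{\cite[Thm. 2.1]{FPSSZ}}]\label{weak}
Consider a $K_{u,u}$-free bipartite graph with parts $P,Y$ of sizes $m,n$. Suppose that, for all $z\ge1$, the neighbourhoods of the vertices of $Y$ have at most $cz^e$ traces on any $z$ vertices of $P$. Then, the graph has $O_{c,e,u}(mn^{1-1/e}+n)$ edges.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{zar}]
Write $I(P',Y')=|R\cap(P'\times Y')|$, for $P'\subset P$ and $Y'\subset Y$. By Lemma \ref{patterns}, Theorem \ref{weak} applies in both directions:
\begin{equation}\label{two}
I(P',Y')\ll|P'|\,|Y'|^{1-1/e}+|Y'|,\qquad I(P',Y')\ll|Y'|\,|P'|^{1-1/d}+|P'|.
\end{equation}
If $n>m^e$ or $m>n^d$, this gives $I(P,Y)\ll m+n$. Otherwise,
$$
r=(m^e/n)^{d/(de-1)}
$$
lies between $1$ and $m$, and we apply Theorem \ref{main}. The fibre $R_y\subset K^d$ of each $y\in Y$ crosses $O(r^{1-1/d})$ cells.

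The cells with less than $u$ points contain $O(r)$ points altogether. By (\ref{two}), they contribute $O(nr^{1-1/d}+m)$ incidences. Any other cell is contained in less than $u$ fibres, and these containments contribute at most $um$ incidences.

The remaining incidences occur in crossed cells. Let $n_\sigma$ be the number of fibres crossing the cell $\sigma$, so that $\sum n_\sigma\ll nr^{1-1/d}$. By (\ref{two}) and H\"older's inequality, their number is
$$
\ll\sum_\sigma\Big(\frac mr\,n_\sigma^{1-1/e}+n_\sigma\Big)\ll\frac mr\,r^{1/e}\big(nr^{1-1/d}\big)^{1-1/e}+nr^{1-1/d}.
$$
For our choice of $r$, both terms are equal to $m^{\frac{de-e}{de-1}}n^{\frac{de-d}{de-1}}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{st}]
Vertical lines contribute at most $m$ incidences. For the other lines, take $d=e=u=2$ in Theorem \ref{zar}.

For the second statement we may assume $0\notin A$. As in \cite{El}, each of the $|A|^2$ lines $y=a(x-b)$, with $a,b\in A$, contains at least $|A|$ points of $(A+A)\times AA$. The first statement yields $|A+A|\,|AA|\gg_q|A|^{5/2}$.
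\end{proof}

\subsection{Lines in space}

Given a set of $n$ lines, a point is \emph{$\rho$-rich} if it lies on at least $\rho$ of them. By a general projection to $K^2$, Corollary \ref{st} shows that $n$ lines in $K^3$ have
\begin{equation}\label{rich}
O_q\big(n^2/\rho^3+n/\rho\big)
\end{equation}
$\rho$-rich points, for all $\rho\ge2$. We also use an elementary remark.

\begin{lemma}\label{sets}
Suppose that some subsets of a set of $n$ elements have at least $2E\sqrt n$ elements each, and that any two of them share at most $E^2$ elements. Then, their sizes add up to at most $2n$.
\end{lemma}

\begin{proof}
Take $M$ of the subsets, with $(M-1)E\le\sqrt n$, and let $\Sigma$ be the sum of their sizes. Then, $n\ge\Sigma-\binom M2E^2\ge\Sigma/2$, and consequently $ME\le\sqrt n$. Hence, one more subset may always be added without violating the condition on $M$, until all are included.
\end{proof}

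The next result and its proof are those of Guth \cite{Guth}, with Corollary \ref{gk} in place of the real partition. For given $\LL$ and $\rho$, we say that a surface \emph{absorbs} a point if it contains more than $\rho/2$ lines of $\LL$ through this point.

\begin{proposition}\label{space}
For $0<\varepsilon<1/2$, there are constants $E,C_0$, depending on $q$ and $\varepsilon$, with the following property. For any set $\LL$ of $n$ lines in $K^3$ and any integer $2\le\rho\le2\sqrt n$, there are at most $2n^{1/2-\varepsilon}$ irreducible surfaces of degree at most $E$, each containing at least $n^{1/2+\varepsilon}$ lines of $\LL$, which absorb all but $C_0\,n^{3/2+\varepsilon}\rho^{-2}$ of the $\rho$-rich points.
\end{proposition}

\begin{proof}
Let $\beta=24(q+1)$. Choose $E$ such that $E^2>\beta$ and $(q+1)^3\beta^2E^{-2\varepsilon}\le1/8$. The implied constants below depend on $q,\varepsilon,E$, but not on $C_0$. We argue by induction on $n$. By taking $C_0$ large, we may assume $n^\varepsilon\ge2E$. Write $B=n^{3/2+\varepsilon}\rho^{-2}$, and note that $n/\rho\le2B$.

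Let $S$ be any set of $\rho$-rich points, and apply Corollary \ref{gk} to it. Consider the irreducible components of the surface containing $Q$. A point of $Q$ which is not absorbed by a component through it lies on at least $\rho/2$ lines not contained in that component. By B\'ezout's theorem, there are at most $2En/\rho=O(B)$ such points.

By Proposition \ref{count}, the set $S\setminus Q$ is divided into at most $((q+1)E)^3$ parts, and a line meets at most $(q+1)E$ of them. Each part has at most $6|S|/E^3$ points. At most $E^3/24$ parts meet more than $\beta n/E^2$ lines of $\LL$, and these contain at most $|S|/4$ points.

Consider a part met by $n'\le\beta n/E^2<n$ lines. If $\rho>2\sqrt{n'}$, it has at most $2n'/\rho=O(B)$ points, by Lemma \ref{sets} applied to the sets of lines through its points. Otherwise, the induction hypothesis gives at most $2n^{1/2-\varepsilon}$ surfaces absorbing all but $C_0(\beta/E^2)^{3/2+\varepsilon}B$ of its points.

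Altogether, $O(n^{1/2-\varepsilon})$ surfaces absorb all points of $S$ except at most
$$
|S|/4+C_0B/8+O(B).
$$
Start with the set of all $\rho$-rich points, of size at most $n^2$, and repeat this procedure $O(\log n)$ times on the points not yet absorbed. We obtain $O(n^{1/2-\varepsilon}\log n)$ distinct surfaces $Z$ absorbing all but $C_0B/6+O(B)$ points.

Let $n_Z$ be the number of lines of $\LL$ in $Z$. Two of the surfaces share at most $E^2$ lines. By Lemma \ref{sets}, the numbers $n_Z\ge2E\sqrt n$ add up to at most $2n$. The others add up to $O(n^{1-\varepsilon}\log n)$. Thus, $\sum n_Z=O(n)$, and at most $2n^{1/2-\varepsilon}$ surfaces have $n_Z\ge n^{1/2+\varepsilon}$. We keep only these. By (\ref{rich}), the discarded surfaces absorb
$$
\ll\sum_Z\big(n^{1/2+\varepsilon}n_Z/\rho^3+n_Z/\rho\big)=O(B)
$$
points. Finally, $C_0B/6+O(B)\le C_0B$ if $C_0$ is large enough.
\end{proof}

\subsection{Proof of Theorem \ref{dist}}

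We use the reduction of Elekes and Sharir \cite{ES}, in a form valid in all characteristics. Let $z\mapsto\bar z$ be the conjugation of $F/K$. Every $K$-linear endomorphism of $F$ is of the form $z\mapsto b\bar z-az$, for a unique $(a,b)\in F^2$. Its graph is a line $\ell_{ab}$ in $\PP_K(F\oplus F)=\PP^3$. By Hilbert's Theorem 90,
\begin{equation}\label{meet}
\ell_{ab}\cap\ell_{a'b'}\ne\emptyset\iff\operatorname{N}(a-a')=\operatorname{N}(b-b').
\end{equation}

Let $\LL$ be the set of the $n=N^2$ lines $\ell_{ab}$ with $a,b\in P$. Lines with the same $a$ are disjoint. Hence, at most $N$ lines of $\LL$ pass through a point or lie in a plane. Since $K$ is infinite, we may work in an affine chart which meets every line and contains all intersection points.

Let $Z$ be an irreducible surface of degree at most $E$, other than a plane. The lines in $Z$ form a family of dimension at most one. Otherwise, infinitely many of them would pass through a general smooth point, and $Z$ would be its tangent plane. Thus, the condition $\ell_{ab}\subset Z$ defines an algebraic set of dimension at most one in the four-dimensional space of the pairs $(a,b)$. Its equations have degree at most $E$, so that the degrees of its components add up to at most $E^4$. An irreducible curve of degree $\delta$ contains at most $\delta N$ points of $P\times P$, because some coordinate is non-constant on it. Therefore, $Z$ contains at most $E^4N$ lines of $\LL$.

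For $N$ large, we have $E^4N<n^{1/2+\varepsilon}$, so that no surface occurs in Proposition \ref{space}. Hence, there are $O(N^{3+2\varepsilon}\rho^{-2})$ $\rho$-rich points for $2\le\rho\le N$. By (\ref{meet}), the number of quadruples in $P^4$ with $\operatorname{N}(a-a')=\operatorname{N}(b-b')$ is
$$
\ll N^2+\sum_{\rho=2}^N\rho\cdot N^{3+2\varepsilon}\rho^{-2}\ll N^{3+3\varepsilon}.
$$
By the Cauchy--Schwarz inequality, there are $\gg N^{1-3\varepsilon}$ distinct values. Since $\varepsilon$ is arbitrary, this ends the proof. \qed

\section{An example}\label{secExample}

Let $K=\F_2(t)$, with the $t$-adic valuation. Take $d=1$, $E=2$, $s=2$ and
$$
T=\{0,\ t^2,\ t,\ t+t^2,\ 1,\ 1+t\},
$$
which satisfies (\ref{hall}). The frame $(1,x,x^2)$ sends the first four points to $(1:0:0)$, and the last two to $(1:1:1)$. The first class is too large, so that we adjoin $t^{-1}e_0$ to the lattice. The new frame is $(t,x,x^2)$, and
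$$
\{0,t^2\}\mapsto(1:0:0),\qquad\{t,t+t^2\}\mapsto(1:1:0),\qquad\{1,1+t\}\mapsto(0:1:1).
$$
The model is the conic $X_0X_2=tX_1^2$. The two lines of its special fibre correspond to the Gauss valuation $\mu_0$ and to the augmented valuation $[\mu_0;x,1]$ of MacLane. The three classes are the types in the sense of \cite{Nart} with representatives $x$, $x+t$ and $x+1$, except that there the residual factor $y$, which corresponds to the first class, is allowed only at level zero.

Let us now check the sharpness of Corollary \ref{st} over $\F_q(t)$. Let $A_j$ be the set of polynomials in $\F_q[t]$ of degree less than $j$. Consider the $N=q^{3j}$ points of $A_j\times A_{2j}$, and the $N$ lines
$$
y=ax+b,\qquad(a,b)\in A_j\times A_{2j}.
$$
Each line contains $q^j$ of the points, so that there are $N^{4/3}$ incidences.

Finally, the hypothesis on the residue field cannot be dropped. The discrete valued field $\overline{\F}_p((t))$ contains finite planes of arbitrarily large order, for which the exponent is $3/2$.

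\end{document}
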